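\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Products of rotations and\\ the dimension of smooth isometric embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed parallelizable Riemannian manifold of dimension $n\ge3$ has a $C^\infty$ isometric embedding in the Euclidean space of dimension $n(n+1)/2+1$. This is within one of the least possible dimension. In particular, the same dimension suffices locally for every smooth metric, and $\RR^7$ suffices for closed orientable $3$-manifolds. For arbitrary closed manifolds we obtain the dimension $n(n+3)/2$. The construction uses products of elementary rotations like those which parameterize Bruhat cells.
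\end{abstract}

\section{Introduction}
\label{sect:intro}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$ and set $s_n=n(n+1)/2$. Metrics and maps are of class $C^\infty$. For $\RR^q$-valued $1$-forms $\beta,\beta'$, we write $\langle\beta,\beta'\rangle$ for their symmetrized inner product. Products of covectors are also symmetrized. A map $F:M\to\RR^q$ induces the tensor $g_F=\langle dF,dF\rangle$. It is \emph{isometric} if $g_F=g$ and \emph{strictly short} if $g-g_F$ is positive definite.

The condition $g_F=g$ is a system of $s_n$ equations in $q$ unknowns. For $q<s_n$ and generic $g$ it has no solution, not even a local one \cite{GR}. Our main result is that one extra unknown is enough.

\begin{theo}
\label{theo:parallel}
If $M$ is parallelizable, then $(M,g)$ has a smooth isometric immersion in $\RR^{s_n+1}$. For $n\ge3$, it has a smooth isometric embedding in $\RR^{s_n+1}$.
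\end{theo}

Any germ of a metric extends to a torus, and orientable $3$-manifolds are parallelizable. This gives two consequences.

\begin{coro}
Every point of a smooth Riemannian $n$-manifold has a neighborhood with a smooth isometric embedding in $\RR^{s_n+1}$.
\end{coro}

\begin{coro}
Every closed orientable Riemannian $3$-manifold has a smooth isometric embedding in $\RR^7$.
\end{coro}

Without a hypothesis on the topology we use $n-1$ more dimensions.

\begin{theo}
\label{theo:all}
Every closed Riemannian $n$-manifold has a smooth isometric embedding in $\RR^{s_n+n}$.
\end{theo}

Smooth isometric embeddings were first constructed by Nash \cite{Nash2}. Gromov \cite{PDR} lowered the dimension to $s_n+2n+3$, and to $5$ for compact surfaces. G\"unther \cite{Gunther} reached $s_n+n+\max(n,5)$, which is the best general bound known to us; see \cite{Petrunin} for a recent account of his method. For $n=3,4$ this bound is $14$ and $19$, while Theorem \ref{theo:all} gives $9$ and $14$.

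Locally, analytic metrics embed in $\RR^{s_n}$ by the Janet--Cartan theorem. So do smooth metrics in low dimensions, under hypotheses on the curvature \cite{BGY,HH}. For arbitrary smooth metrics, the local bounds known to us are all at least $s_n+n-1$ \cite{Greene,PDR,Poznyak}. Closing the gap between $s_n$ and these bounds is a long-standing problem, discussed with related conjectures in Gromov's survey \cite{Gromov17}. We claim no novelty for $n=2$.

We use a product of rotations which also appears in the work of Goulart and Saldanha \cite{GS}. Let $e_1,\ldots,e_{m+1}$ be the standard basis of $\RR^{m+1}$ and let $\alpha_i(\theta)\in\SO_{m+1}$ be the rotation by the angle $\theta$ from $e_i$ towards $e_{i+1}$. In their study of locally convex curves, they parameterize each Bruhat cell of the spin group by a product of such rotations, one for each letter of a reduced word. For the word $a_1\cdots a_m$, the product is
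\begin{equation}
\label{eq:Psi}
\Psi=\alpha_1(\theta_1)\alpha_2(\theta_2)\cdots\alpha_m(\theta_m).
\end{equation}
Each new angle turns one column of $\Psi$ around a circle and leaves the previous columns fixed. We let the angles oscillate on $M$ at widely separated frequencies. This fits $m$ Nash spirals, with mutually orthogonal curvature vectors, into only $m+1$ normal directions.

The following data tell us where to place the spirals. A list of covectors at $x$ is \emph{sufficient} if, for some hyperplane $V\subset T_xM$, the restrictions of their squares span all quadratic forms on $V$. A \emph{twisting system} for an immersion $f_0:M\to\RR^q$ consists of:
\begin{itemize}
\item $1$-forms $\xi_1,\ldots,\xi_m$ which are sufficient at every point;
\item pairwise orthogonal normal vector fields $\bn_1,\ldots,\bn_{m+1}$ of length at most $1$, such that $\bn_1,\ldots,\bn_{i+1}$ have length $1$ wherever $\xi_i\ne0$.
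\end{itemize}
At least $s_{n-1}$ of the forms are nonzero at each point, so that $q\ge n+s_{n-1}+1=s_n+1$.

\begin{theo}
\label{theo:twist}
A strictly short immersion $f_0:M\to\RR^q$ which admits a twisting system is a uniform limit of smooth isometric immersions. If $q>2n$, these can be taken to be embeddings.
\end{theo}

The spirals give an approximate solution, which must then be corrected. The perturbation theorems of Nash and G\"unther apply to \emph{free} maps, whose first and second derivatives are linearly independent. These do not exist for $q<s_n+n$, so we work with a weaker condition.

A \emph{jet} at $x$ is a pair of linear maps $E:T_xM\to\RR^q$ and $A:\Sym^2T_xM\to\RR^q$, with $E$ injective. Write $W=W^\top+W^\perp$ for the components of a vector along the image of $E$ and orthogonal to it. A covector $\xi\ne0$ is \emph{noncharacteristic} if $A^\perp$ is injective on $\Sym^2(\ker\xi)$. A jet is \emph{nondegenerate} if it has a noncharacteristic covector. Both conditions are open. The distance between two jets at the same point is $\max(|E-E'|,|A-A'|)$. Using the Levi-Civita connection of $g$, set
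\[ \|u\|_j=\max_{i\le j}\,\sup_M|\nabla^iu|,\qquad J_\Lambda F=(dF,\Lambda^{-1}\nabla^2F). \]

\begin{theo}
\label{theo:perturb}
Let $q>s_n$, let $\cK$ be a compact set of nondegenerate jets and let $B\ge1$. There exist $\eta,\bar\sigma>0$ and an integer $k\ge1$ with the following property. Consider $1\le\Lambda\le\mu$, $\delta=\Lambda/\mu$ and $0<\sigma\le\bar\sigma$. Let $F:M\to\RR^q$ be such that $J_\Lambda F$ takes values in $\cK$ and
\begin{gather}
\label{eq:high}
\|dF\|_{k+1}\le\Lambda\mu^k,\\
\label{eq:defect}
\sigma^B\le\delta,\qquad \|g_F-(1-\sigma\delta^2)g\|_0\le\eta\sigma\delta^2.
\end{gather}
Then there is a smooth isometric map $F_\infty$ such that $\|F_\infty-F\|_0\le1/\mu$ and $J_\Lambda F_\infty$ is everywhere within $2\sigma^{1/4}$ of $J_\Lambda F$.
\end{theo}

Several ingredients are borrowed. Spirals and the decomposition of a metric into squares are due to Nash \cite{Nash1}, and tangential corrections to Kuiper \cite{Kuiper}. Characteristic covectors are studied in \cite{BGY}. The absorption of errors by repeated adjustment of amplitudes is due to K\"all\'en \cite{Kallen}. Smoothing before each stage and corrugations based on the Bessel function appear in \cite{CDS}. Our treatment of oscillating errors is a WKB expansion, akin to the iterated integration by parts in \cite{CHI}.

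Section \ref{sect:jets} contains the linear algebra needed for Theorem \ref{theo:perturb}, which is proved in Section \ref{sect:waves}. In Section \ref{sect:rotations} we build the spirals from the product \eqref{eq:Psi}. Theorem \ref{theo:twist} is proved in Section \ref{sect:immersions}. In Section \ref{sect:systems} we construct twisting systems and deduce Theorems \ref{theo:parallel} and \ref{theo:all}. Section \ref{sect:final} records a variant and some remaining questions.

\section{Nondegenerate jets}
\label{sect:jets}

Extend the inner product of $\RR^q$ bilinearly to $\CC^q$; the notation $|W|$ refers to the Hermitian norm. For a jet $(E,A)$ and a covector $\xi$ at $x$, define
\[ P_\xi:\CC^q\to\Sym^2T_x^*M\otimes\CC,\qquad
P_\xi W=\ii\,\xi\,\langle E,W\rangle-\langle A,W^\perp\rangle. \]

\begin{lemma}
\label{lemma:symbol}
Let $\xi\ne0$. The map $P_\xi$ is onto if and only if $\xi$ is noncharacteristic. A nonzero $W\in\ker P_\xi$ has $W^\perp\ne0$. The noncharacteristic covectors of a nondegenerate jet are dense in $T_x^*M$.
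\end{lemma}

\begin{proof}
The map $P_\xi$ takes the vectors with $W^\perp=0$ bijectively to the products $\xi\zeta$, which are the quadratic forms vanishing on $\ker\xi$. Modulo these forms, $-P_\xi$ is the transpose of the restriction of $A^\perp$ to $\Sym^2(\ker\xi)$. This proves the first two claims. The third holds because the maximal minors of $P_\xi$ are polynomials in $\xi$.
\end{proof}

In the next lemma the cutoff functions live on the space of jets. A single finite list of phases will thus serve for all the maps we meet.

\begin{lemma}
\label{lemma:phases}
Let $q>s_n$ and let $\cK'$ be a compact set of nondegenerate jets. There exist $\eta>0$ and, for $1\le i\le I$, a function $\varphi_i$ on $M$ and a function $\chi_i$ on the space of jets with compact support $\cK_i$. There also exist linear functionals $c_i$ on symmetric tensors and vectors $W_i^0\in\CC^q$, depending smoothly on a jet near $\cK_i$. These satisfy:
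\begin{enumerate}
\item On $\cK'$, every symmetric tensor $\gamma$ equals $\sum_i\chi_i^2\,c_i(\gamma)\,d\varphi_i^2$.
\item On $\cK_i$, we have $c_i(\gamma)>0$ whenever $|\gamma-g|\le3\eta$.
\item On $\cK_i$, the covectors $d\varphi_i$ and $d\varphi_i\pm d\varphi_j$, $j<i$, are noncharacteristic.
\item $P_{d\varphi_i}W_i^0=0$ and $|(W_i^0)^\perp|^2=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a jet in $\cK'$, at a point $x$. There are $s_n$ covectors whose squares form a basis in which $g_x$ has positive coordinates. Indeed, the sum of any basis of squares is positive definite, and a linear change of variables takes it to $g_x$. By Lemma \ref{lemma:symbol} we may take these covectors to be noncharacteristic. Write them as differentials at $x$ of functions on $M$. The same properties hold in a contractible neighborhood of the jet, where we let the $c_i$ be the coordinates in this basis.

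Cover $\cK'$ by finitely many such neighborhoods and choose cutoffs, compactly supported in them, whose squares add up to $1$ on $\cK'$. List all the functions as $\varphi_1,\ldots,\varphi_I$, repeating each cutoff $s_n$ times. This gives the first two items for small $\eta$.Now replace $\varphi_i$ by $R^i\varphi_i$ and $c_i$ by $R^{-2i}c_i$. Being noncharacteristic is open and invariant under scaling, so the third item holds for large $R$. Finally, $\ker P_{d\varphi_i}$ is a vector bundle of rank $q-s_n>0$ over a contractible set. It has a nowhere vanishing section, which Lemma \ref{lemma:symbol} allows us to normalize.
\end{proof}

\section{Small waves}
\label{sect:waves}

We use two standard facts \cite[Appendix A]{Hormander}. There are linear smoothing operators $S_\theta$, $\theta\ge1$, on functions on $M$ such that, for $j\le l$,
\[ \|S_\theta u\|_l\le C\theta^{l-j}\|u\|_j,\qquad \|u-S_\theta u\|_j\le C\theta^{j-l}\|u\|_l. \]
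Also, tensor fields satisfy $\|h\|_j\le C\|h\|_0^{1-j/l}\|h\|_l^{j/l}$. Here $C$ depends only on $j$, $l$ and $(M,g)$.

Fix $\cK$ and $B$ as in Theorem \ref{theo:perturb}. Choose $r\in(0,1)$ such that the pairs $(E,A)$ within distance $2r$ of $\cK$ form a compact set $\cK'$ of nondegenerate jets. Fix the data of Lemma \ref{lemma:phases} for $\cK'$, including $\eta$.

\begin{lemma}
\label{lemma:stage}
Let $0<\epsilon\le1/100$, $k=\lceil(B+2)/\epsilon\rceil$ and $k'\ge1$. There exists $\sigma_*(\epsilon,k')>0$ with the following property. Assume that $1\le\Lambda\le\mu$, $\sigma\le\sigma_*(\epsilon,k')$, that $J_\Lambda F$ is within $r$ of $\cK$, and that \eqref{eq:high} and \eqref{eq:defect} hold. Set
\[ \sigma'=\sigma^{5/4},\qquad\mu'=\sigma^{-4\epsilon}\mu,\qquad\delta'=\Lambda/\mu'. \]
Then there is a map $F'$ which satisfies \eqref{eq:defect} with $\sigma',\delta'$ in place of $\sigma,\delta$, and
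\begin{align}
\label{eq:newhigh}
\|dF'\|_{j+1}&\le\Lambda(\mu')^j, && 1\le j\le k',\\
\label{eq:increment}
\|F'-F\|_j&\le\sigma^{1/4}\Lambda(\mu')^{j-2}, && 0\le j\le k+2.
\end{align}
\end{lemma}

\begin{proof}
Set
\[ K=\sigma^{-\epsilon},\qquad\theta=K\mu,\qquad\rho=K^2\mu,\qquad\omega=K^3\mu, \]
so that $\mu'=K^4\mu$ and $K^{-k}\le\sigma^2\delta$. Constants may depend on $\epsilon$, on the order of differentiation and on the fixed data, but not on $F,\Lambda,\mu,\sigma$. We take $\sigma$ small in terms of finitely many of them. Write $X=\cO(t)$ if $\|X\|_j\le C_j\,t\rho^j$ for every $j\ge0$.

\smallskip\noindent\emph{Smoothing.}
After a translation, $F$ vanishes somewhere. Then $\|F\|_1\le C$, $\|F\|_2\le C\Lambda$ and $\|F\|_{k+2}\le C\Lambda\mu^k$. The map $\tilde F=S_\theta F$ satisfies
\begin{equation}
\label{eq:smooth}
\begin{gathered}
\|\tilde F\|_{j+1}\le C\theta^j,\qquad\|\tilde F\|_{j+2}\le C\Lambda\theta^j\qquad(j\ge0),\\
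\|\tilde F-F\|_j\le CK^{-k}\Lambda\theta^{j-2}\le C\sigma^2\delta\Lambda\theta^{j-2}\qquad(j\le k+2).
\end{gathered}
\end{equation}
Thus $(E,A)=J_\Lambda\tilde F$ takes values in $\cK'$, and $E,A=\cO(1)$. From now on, functions of a jet are evaluated on $(E,A)$; they are $\cO(1)$ by the chain rule. Those defined only near $\cK_i$ will multiply only sections supported in $M_i=(J_\Lambda\tilde F)^{-1}(\cK_i)$.

Set $b=\sigma^{1/2}\delta$ and
\[ \gamma_0=b^{-2}\big((1-\sigma'\delta'^2)g-g_{\tilde F}\big). \]
By \eqref{eq:smooth}, $\|g_{\tilde F}-g_F\|_0\le C\sigma^2\delta^2$, so that $\|\gamma_0-g\|_0\le2\eta$. We also have $\|b^2\gamma_0\|_l\le C\theta^l$ for all $l$. Interpolation gives $\|\gamma_0\|_j\le C(b^{-2/l}\theta)^j$ for $l\ge j$. Since $b^{-2}\le\sigma^{-2B-1}$, we have $b^{-2/l}\le K$ once $l\ge(2B+1)/\epsilon$. Hence $\gamma_0=\cO(1)$. Our aim is to add $b^2\gamma_0$ to $g_{\tilde F}$.

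\smallskip\noindent\emph{The linear equation.}
Write $\widehat W=W^\perp+(\Lambda/\omega)W^\top$, and let $\sym$ denote symmetrization. For any map $u$ we have $\langle d\tilde F,du\rangle=\sym\nabla\langle E,u\rangle-\Lambda\langle A,u\rangle$. For a real function $\psi$ and a map $W:M\to\CC^q$, this gives
\begin{equation}
\label{eq:linear}
\langle d\tilde F,d(e^{\ii\omega\psi}\widehat W)\rangle
=\Lambda e^{\ii\omega\psi}\big(P_{d\psi}+K^{-1}\cR\big)W,
\end{equation}
where
\[ \cR W=\rho^{-1}\sym\nabla\langle E,W\rangle-(\Lambda/\rho)\langle A,W^\top\rangle. \]
The operator $\cR$ preserves the class $\cO(t)$ and does not increase supports.

Let $\psi$ be one of $\varphi_i$, $2\varphi_i$, or $\varphi_i\pm\varphi_j$ with $j<i$. Near $\cK_i$, the map $P=P_{d\psi}$ has the smooth right inverse $Q_\psi=P^*(PP^*)^{-1}$. On maps supported in $M_i$, define
\[ \cN_\psi=\sum_{l=0}^{k-1}(-K^{-1}Q_\psi\cR)^l. \]
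If $W=\cO(1)$ is supported in $M_i$, a telescoping sum yields
\begin{equation}
\label{eq:parametrix}
(P_{d\psi}+K^{-1}\cR)\,\cN_\psi W=P_{d\psi}W+\cO(K^{-k}).
\end{equation}

\smallskip\noindent\emph{The amplitudes.}
Consider a symmetric tensor field $\gamma=\cO(1)$ with $\|\gamma-g\|_0\le3\eta$. Set
\[ a_i=\chi_i\sqrt{c_i(\gamma)},\qquad W_i=\cN_{\varphi_i}(a_iW_i^0),\qquad
u=\frac b\omega\sum_i\re\big(e^{\ii\omega\varphi_i}\widehat W_i\big). \]
By \eqref{eq:linear} and \eqref{eq:parametrix}, $u$ is very nearly an infinitesimal bending:
\begin{equation}
\label{eq:bending}
\|\langle d\tilde F,du\rangle\|_0\le Cb\Lambda\omega^{-1}K^{-k}.
\end{equation}
We have $du=b\sum_i\re(e^{\ii\omega\varphi_i}\beta_i)$, where
\[ \beta_i=\ii\,d\varphi_i\otimes\widehat W_i+\omega^{-1}d\widehat W_i
=\ii\,a_i\,d\varphi_i\otimes(W_i^0)^\perp+K^{-1}\mathcal L_ia_i. \]
Here $\mathcal L_i$ is a linear differential operator which preserves the class $\cO(t)$. Therefore
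\begin{equation}
\label{eq:quadratic}
b^{-2}\langle du,du\rangle=\cM(\gamma)+\sum_\psi\re(e^{\ii\omega\psi}h_\psi),\qquad
\cM(\gamma)=\frac12\sum_i\langle\beta_i,\bar\beta_i\rangle.
\end{equation}
The first sum runs over $\psi=2\varphi_i$ and $\psi=\varphi_i\pm\varphi_j$, $j<i$. The corresponding tensor $h_\psi=\cO(1)$ is supported in $M_i$.

Lemma \ref{lemma:phases} shows that $\cM(\gamma)=\gamma+K^{-1}\mathcal E(\gamma)$, where $\mathcal E(\gamma)=\cO(1)$ is a quadratic expression in the $a_i$ and the $\mathcal L_ia_i$. If two fields $\gamma$ as above differ by $\cO(t)$, then so do their amplitudes $a_i$, and hence so do their images under $\mathcal E$. Define
\[ \gamma_{l+1}=\gamma_0-K^{-1}\mathcal E(\gamma_l),\qquad0\le l\le k. \]
By induction, $\|\gamma_l-g\|_0\le3\eta$ and $\gamma_{l+1}-\gamma_l=\cO(K^{-l-1})$. We choose $\gamma=\gamma_k$, so that
\begin{equation}
\label{eq:mean}
\cM(\gamma)-\gamma_0=\gamma_k-\gamma_{k+1}=\cO(K^{-k}).
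\end{equation}

\smallskip\noindent\emph{The new map.}
Set $V_\psi=\cN_\psi Q_\psi h_\psi$ and
\[ u'=-\frac{b^2}{2\Lambda}\sum_\psi\re\big(e^{\ii\omega\psi}\widehat V_\psi\big),\qquad F'=\tilde F+u+u'. \]
By \eqref{eq:linear} and \eqref{eq:parametrix}, the term $2\langle d\tilde F,du'\rangle$ cancels the oscillating part of $\langle du,du\rangle$, up to an error at most $Cb^2K^{-k}$. With $t=b\omega/\Lambda=\sigma^{1/2}K^3\le1$, we have
\begin{equation}
\label{eq:sizes}
\|u\|_j\le Ct\Lambda\omega^{j-2},\qquad\|u'\|_j\le Ct^2\Lambda\omega^{j-2}\qquad(j\ge0).
\end{equation}
In particular, $2\langle du,du'\rangle+\langle du',du'\rangle$ is bounded by $Cb^2t$. Since $K^{-k}\le t^2$, the right hand side of \eqref{eq:bending} is also at most $Cb^2t$. Together with \eqref{eq:quadratic} and \eqref{eq:mean}, this gives
\[ \|g_{F'}-(1-\sigma'\delta'^2)g\|_0=\|g_{F'}-g_{\tilde F}-b^2\gamma_0\|_0
\le Cb^2t=C\sigma^{1/4-11\epsilon}\,\sigma'\delta'^2. \]
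This is at most $\eta\sigma'\delta'^2$ for small $\sigma$. Moreover, $\delta'\ge\sigma^{B+4\epsilon}\ge(\sigma')^B$.

Finally, \eqref{eq:smooth} and \eqref{eq:sizes} give $\|dF'\|_{j+1}\le CK^{-j}\Lambda(\mu')^j$ for all $j$. They also give $\|F'-F\|_j\le C(\sigma^2K^6+tK^2)\Lambda(\mu')^{j-2}$ for $j\le k+2$. For small $\sigma$, these imply \eqref{eq:newhigh} and \eqref{eq:increment}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:perturb}]
For $p\ge1$, let $k_p$ be the integer attached to $\epsilon=1/(100p)$ in Lemma \ref{lemma:stage}, and let $\sigma^{(p)}=\sigma_*(1/(100p),k_{p+1})$. Take $k=k_1$. Take $\bar\sigma\le\sigma^{(1)}$ so small that, for every $\sigma\le\bar\sigma$, the numbers $\sigma_i=\sigma^{(5/4)^i}$ satisfy $\sum_i\sigma_i^{1/4}\le2\sigma^{1/4}\le r$.

Start with $F_0=F$ and $\mu_0=\mu$, at level $p=1$. Given $F_i$ and $\mu_i$ at level $p$, apply the lemma with $\epsilon_i=1/(100p)$ and $k'=k_{p+1}$ to obtain $F_{i+1}$ and $\mu_{i+1}$. Pass to level $p+1$ if $\sigma_{i+1}\le\sigma^{(p+1)}$, and otherwise remain at level $p$. In both cases \eqref{eq:newhigh} provides hypothesis \eqref{eq:high} for the next step. By \eqref{eq:increment}, step $i$ moves the jet by at most $\sigma_i^{1/4}$, so all the jets stay within $r$ of $\cK$. The process therefore continues indefinitely, and the level tends to infinity.

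Since $\epsilon_i\to0$ and $|\log\sigma_i|$ grows geometrically,
\[ \log\mu_{i+1}=\log\mu+4\sum_{l\le i}\epsilon_l|\log\sigma_l|=o(|\log\sigma_i|). \]
Hence \eqref{eq:increment} shows that $\sum_i\|F_{i+1}-F_i\|_j<\infty$ for every $j$. The limit $F_\infty$ is smooth, and it is isometric by \eqref{eq:defect}. The cases $j=0,1,2$ of \eqref{eq:increment} give the stated bounds.
\end{proof}

\section{Products of rotations}
\label{sect:rotations}

Write $\Psi_i=\alpha_1(\theta_1)\cdots\alpha_i(\theta_i)$, with $\Psi_0$ the identity and $\Psi_m=\Psi$. Regard $\RR^{i+1}$ as the span of $e_1,\ldots,e_{i+1}$ and let $\Pi_i$ be the span of $e_i,e_{i+1}$. The next lemma is the property of the product \eqref{eq:Psi} that we need.

\begin{lemma}
\label{lemma:columns}
We have $\Psi e_i=\Psi_{i-1}(\cos\theta_i\,e_i+\sin\theta_i\,e_{i+1})$. The plane $\Psi_{i-1}\Pi_i$ lies in $\RR^{i+1}$ and is orthogonal to $\Psi e_1,\ldots,\Psi e_{i-1}$.
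\end{lemma}

\begin{proof}
The rotation $\alpha_l$ fixes $e_j$ for $j<l$. Thus $\Psi e_i=\Psi_ie_i$, and $\Psi e_j=\Psi_{i-1}e_j$ for $j<i$. The orthogonal matrix $\Psi_{i-1}$ preserves $\RR^{i+1}$.
\end{proof}

If $\xi_i=d\phi_i$, we could take $\theta_i$ to be a large multiple of $\phi_i$. In general $\xi_i$ has only approximate local primitives, and we need a substitute for the circle in which several phases take turns. Let $y_*$ be the first positive zero of the Bessel function $y\mapsto\frac1{2\pi}\int_0^{2\pi}e^{\ii y\sin\tau}d\tau$, and let
\[ Y=\{(y_0,\ldots,y_n)\in[0,y_*]^{n+1}\mid\max_cy_c=y_*\}. \]
Fix rationally independent reals $\nu_0,\ldots,\nu_n$. On $\TT^{n+1}=(\RR/2\pi\ZZ)^{n+1}$, set $\partial=\sum_c\nu_c\,\partial/\partial\tau_c$. A function of $y\in Y$ is called smooth if it extends smoothly to a neighborhood of $Y$.

\begin{lemma}
\label{lemma:spiral}
There exist smooth functions $z:Y\times\TT^{n+1}\to\CC$, $T:Y\times\TT^{n+1}\to\RR$ and $p:Y\to\RR$ such that
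\[ \tfrac12\le|\partial^2z|\le\tfrac32,\qquad|\partial z|^2+2\,\partial T=p(y). \]
Both $z$ and $T$ are independent of $\tau_c$ when $y_c=0$.
\end{lemma}

\begin{proof}
The function $Z=\exp(\ii\sum_cy_c\sin\tau_c)$ has modulus $1$. Its mean over $\TT^{n+1}$ is a product of Bessel functions, and vanishes for $y\in Y$. Its Fourier series converges uniformly in $(y,\tau)$. Choose a finite partial sum $\sum_{l\ne0}Z_l(y)e^{\ii l\cdot\tau}$ within $1/2$ of $Z$, and set
\[ z=-\sum_{l\ne0}(l\cdot\nu)^{-2}Z_l(y)e^{\ii l\cdot\tau}. \]
Let $p(y)$ be the mean of $|\partial z|^2$. Then $p-|\partial z|^2$ is a trigonometric polynomial with zero mean, and we obtain $T$ by dividing its coefficients by $2\ii\,l\cdot\nu$. All these operations preserve independence of $\tau_c$.
\end{proof}

Now fix a twisting system. Let $G=G_x$ be the diagonal bilinear form on $\RR^{m+1}$ with entries $|\bn_j(x)|^2$. By definition,
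\begin{equation}
\label{eq:gram}
\xi_i(x)\ne0,\quad X\in\RR^{i+1}\qquad\Longrightarrow\qquad G_x(X,\cdot)=\langle X,\cdot\rangle.
\end{equation}
A \emph{profile} is a smooth tensor field $\Phi(x,y,\tau)$ on $M$, possibly vector valued, with parameters $y\in Y$ and $\tau=(\tau_{ic})\in(\TT^{n+1})^m$. We require it to be independent of $\tau_{1c},\ldots,\tau_{mc}$ when $y_c=0$. Let $\partial_i$ be the operator $\partial$ acting on the $i$-th torus. For $L\ge1$, define lengths
\[ \ell_i=L^{(3^{m-i}-1)/2}\quad(0\le i\le m),\qquad\text{so that}\quad\ell_m=1,\quad\ell_{i-1}=L\ell_i^3. \]
The \emph{fast derivative} of a profile is the profile
\[ \cD\Phi=\sum_{i=1}^m\ell_i^{-1}\,\xi_i\otimes\partial_i\Phi. \]
It treats $x$ and $y$ as constants.

Let $z_i$ and $T_i$ be the functions $z$ and $T$ on the $i$-th torus. We regard $z_i$ as a vector in $\Pi_i\simeq\CC$. Write $\partial_i^2z_i=r_i(\cos\theta_i\,e_i+\sin\theta_i\,e_{i+1})$ with $r_i\in[\frac12,\frac32]$. With these angles, the matrices $\Psi_i$ are profiles. Set
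\begin{gather*}
v_i=\ell_i^2\,\Psi_{i-1}z_i,\qquad v=\sum_iv_i,\qquad H=p(y)\sum_i\ell_i^2\xi_i^2,\\
w=\sum_i\ell_i^3\,T_i\,\xi_i-\sum_{j<i}G(\cD v_j,v_i).
\end{gather*}
The vector $v$ will be a normal displacement and the covector $w$ a tangential one. The tensor $H$ does not depend on $\tau$.

\begin{lemma}
\label{lemma:model}
With constants independent of $L$, we have $\cD v=O(\ell_1)$, $\cD^jv=O(1)$ for $j\ge2$, and $\cD^jw=O(\ell_1^3)$ for $j\ge0$. Moreover,
\begin{align}
\label{eq:second}
\cD^2v&=\sum_ir_i\,\xi_i^2\,\Psi e_i+O(1/L),\\
\label{eq:first}
G(\cD v,\cD v)+2\sym\cD w&=H+O(1/L).
\end{align}
\end{lemma}

\begin{proof}
The matrix $\Psi_{i-1}$ involves only the first $i-1$ tori. A fast derivative falling on it contributes a factor at most $C\ell_{i-1}^{-1}=C\ell_i^{-1}\cdot L^{-1}\ell_i^{-2}$. Hence
\begin{equation}
\label{eq:vi}
\cD^jv_i=\ell_i^{2-j}\Big(\xi_i^{\otimes j}\otimes\Psi_{i-1}\partial_i^jz_i+O(L^{-1}\ell_i^{-2})\Big).
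\end{equation}
This gives the three bounds and, with Lemma \ref{lemma:columns}, Equation \eqref{eq:second}.

By the Leibniz rule, the left hand side of \eqref{eq:first} equals
\[ \sum_i\Big(G(\cD v_i,\cD v_i)+2\ell_i^2(\partial_iT_i)\,\xi_i^2\Big)-2\sum_{j<i}G(\cD^2v_j,v_i). \]
From \eqref{eq:gram} and \eqref{eq:vi}, $G(\cD v_i,\cD v_i)=\ell_i^2|\partial_iz_i|^2\xi_i^2+O(1/L)$. By Lemma \ref{lemma:spiral}, the first sum is therefore $H+O(1/L)$. For $j<i$, the main term $r_j\xi_j^2\Psi e_j$ of $\cD^2v_j$ is $G$-orthogonal to $v_i$, by \eqref{eq:gram} and Lemma \ref{lemma:columns}. Thus $G(\cD^2v_j,v_i)=O(L^{-1}\ell_j^{-2}\ell_i^2)=O(1/L)$.
\end{proof}

\section{Isometric immersions}
\label{sect:immersions}

We first turn profiles into tensor fields on $M$. Given $\kappa>0$, cover $M$ by open sets on each of which every $\xi_i$ is within $\kappa$ of an exact form. Take a triangulation whose stars refine this cover. Let $U_c$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $c$-simplices. This union is disjoint, and $U_0,\ldots,U_n$ cover $M$. We may therefore choose a smooth map $y:M\to Y$ and functions $\phi_{ic}$ on $M$ such that
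\[ |d\phi_{ic}-\xi_i|\le\kappa\quad\text{on the support of }y_c. \]
For a profile $\Phi$ and $\lambda>0$, let $\Phi^\lambda$ be the field obtained by substituting $y=y(x)$ and $\tau_{ic}=\lambda\ell_i^{-1}\nu_c\phi_{ic}(x)$.

\begin{lemma}
\label{lemma:realize}
For every profile $\Phi$ and every $j$,
\[ \limsup_{\lambda\to\infty}\big\|\lambda^{-j}\nabla^j\Phi^\lambda-(\cD^j\Phi)^\lambda\big\|_0\le C\kappa. \]
The constant depends on $\Phi$, $L$ and $j$, but not on $\kappa\le1$ or on the choices above.
\end{lemma}

\begin{proof}
Only the terms in which all $j$ derivatives fall on the variables $\tau_{ic}$ contribute to the limit. At a point where $y_c=0$, a term involving $\partial/\partial\tau_{ic}$ vanishes. In the remaining terms, each factor $d\phi_{ic}$ is within $\kappa$ of $\xi_i$.
\end{proof}

We also use the Nash--Kuiper theorem, in the following approximate form \cite{Nash1,Kuiper}, \cite[Chapter 21]{EM}. Let $q>n$ and let $f_0:M\to\RR^q$ be an immersion which is strictly short for a metric $g'$. Then there are smooth immersions $f$, regularly homotopic to $f_0$, with $\|f-f_0\|_0$ and $\|g_f-g'\|_0$ as small as we wish. If $q>2n$, a $C^1$-small perturbation makes $f$ an embedding. No bound on the higher derivatives of $f$ will be needed.

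\begin{proof}[Proof of Theorem \ref{theo:twist}]
Let $\cK_0$ be the set of all jets
\[ \Big(E,\ \sum_ir_i\,\xi_i(x)^2\,N\Psi e_i\Big). \]
Here $x\in M$, the map $E:T_xM\to\RR^q$ is isometric, $r_i\in[\frac12,\frac32]$, and $\Psi$ is any product \eqref{eq:Psi}. The linear map $N:\RR^{m+1}\to\RR^q$ has image orthogonal to that of $E$ and induces the form $G_x$. The set $\cK_0$ is compact. By \eqref{eq:gram}, the vectors $N\Psi e_i$ with $\xi_i(x)\ne0$ are orthonormal. Since the $\xi_i(x)$ are sufficient, all jets in $\cK_0$ are nondegenerate.

Let $\cK$ be a compact neighborhood of $\cK_0$ consisting of nondegenerate jets. Apply Theorem \ref{theo:perturb} with $B=3^m$ to obtain $\eta$, $\bar\sigma$ and $k$. We now choose $L$, $\kappa$, $f$ and $\lambda$, in this order. The constants implicit in $O(\cdot)$ are independent of all four.

For large $L$, set
\[ a=1/\ell_0,\qquad\sigma=L^{-1/2},\qquad\delta=aL^{-1/8}. \]
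Then $\sigma\le\bar\sigma$, $\sigma^B=aL^{-1/2}\le\delta$ and $a\ell_1^3=1/L$. Choose $\kappa$ so that the bound in Lemma \ref{lemma:realize} is less than $a^2$ for $\Phi=v,w$ and $j\le k+2$. The substitution $y=y(x)$ turns $H$ into a tensor field on $M$ which does not depend on $\lambda$. The metric
\[ g'=(1-\sigma\delta^2)g-a^2H \]
equals $g+O(1/L)$, so $f_0$ is strictly short for it. Choose $f$ as in the Nash--Kuiper theorem, as close to $f_0$ as desired, with $\|g_f-g'\|_0\le a^2/L$. The normal bundles of $f$ and $f_0$ are isometrically isomorphic. Transporting the fields $\bn_j$, we obtain a field $N$ of linear maps from $\RR^{m+1}$ to the normal spaces of $f$ which induces the form $G$.

Let $\sharp$ take covectors to vectors by means of $g_f$, and define
\[ F=f+\lambda^{-1}\big(a\,Nv^\lambda+a^2\,df(w^\lambda)^\sharp\big). \]
The fields $f$ and $N$ are fixed, so the terms in which they are differentiated are of lower order in $\lambda$. For large $\lambda$ and $1\le j\le k+2$, Lemma \ref{lemma:realize} gives
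\begin{equation}
\label{eq:F}
\lambda^{1-j}\nabla^j(F-f)=a\,N(\cD^jv)^\lambda+a^2\,df\big((\cD^jw)^\lambda\big)^\sharp+O(a^3).
\end{equation}
The first term on the right is normal to $f$. The second is tangent to $f$, and is $O(a/L)$ by Lemma \ref{lemma:model}. For $j=1$ we obtain $dF=df+O(1/L)$ and, by \eqref{eq:first},
\[ g_F=g_f+a^2H+O(a^2/L)=(1-\sigma\delta^2)g+O(a^2/L). \]
Since $\sigma\delta^2=a^2L^{-3/4}$, condition \eqref{eq:defect} holds for large $L$.

Set $\Lambda=a\lambda$ and $\mu=L^{1/8}\lambda$. Then $\Lambda/\mu=\delta$, and $1\le\Lambda\le\mu$ for large $\lambda$. By \eqref{eq:F} and \eqref{eq:second}, the jet $J_\Lambda F$ is within $O(1/L)$ of $\cK_0$, and hence lies in $\cK$. Also,
\[ \|dF\|_{k+1}=O(a\lambda^{k+1})=O(L^{-k/8}\Lambda\mu^k), \]
which gives \eqref{eq:high}. Theorem \ref{theo:perturb} now provides a smooth isometric map $F_\infty$. We have $\|dF_\infty-df\|_0\le1/8$ for large $L$, and $\|F_\infty-f\|_0\to0$ as $\lambda\to\infty$.

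If $q>2n$, take $f$ to be an embedding. Since $g_f$ is close to $g$, there exists $d_0>0$ such that $|f(x)-f(x')|\ge\frac12d(x,x')$ whenever $d(x,x')\le d_0$. The bound on $dF_\infty-df$ shows that $F_\infty$ separates such pairs of distinct points. On the remaining pairs, $|f(x)-f(x')|$ has a positive lower bound, so $F_\infty$ separates them for large $\lambda$.
\end{proof}

\section{Twisting systems}
\label{sect:systems}

A homothety makes any immersion strictly short. It therefore remains to find one immersion with a twisting system. Throughout this section, $s=s_{n-1}=s_n-n$.

\begin{proof}[Proof of Theorem \ref{theo:parallel}]
By Hirsch's theorem \cite{Hirsch}, a parallelizable $n$-manifold immerses in $\RR^{n+1}$, with trivial normal bundle. Regarded as a map to $\RR^{s_n+1}$, this immersion has $s+1$ orthonormal normal fields. Given a coframe $\zeta_1,\ldots,\zeta_n$, take the $s$ forms $\zeta_i+\zeta_j$, $1\le i\le j\le n-1$. Their squares span the quadratic forms on $\ker\zeta_n$. We thus have a twisting system, and Theorem \ref{theo:twist} applies. For $n\ge3$ we have $s_n+1>2n$.
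\end{proof}

On a general manifold, $s$ forms need not be sufficient everywhere. We estimate the size of the set where more are required.

\begin{lemma}
\label{lemma:codim}
For $j\ge0$, the lists of $s+j$ covectors at a point which are not sufficient form a closed semialgebraic set of codimension at least $2j+2$.
\end{lemma}

\begin{proof}
Let $V^*$ be the cotangent space. Given a list of covectors and $\xi\ne0$, consider the span of their squares in $\Sym^2(V^*/\RR\xi)$. Call its maximal dimension the \emph{rank} of the list. The maximum is attained for $\xi$ in a dense open set. A list is sufficient if and only if its rank is $s$, and this is an open semialgebraic condition.

Fix a list of rank less than $s$. Let $C$ be the semialgebraic set of covectors which can be appended without increasing the rank. We claim that $\dim C\le n-2$. Otherwise $C$ contains a piece of smooth hypersurface. Choose $\xi$ attaining the rank and transverse to this piece at some point. The image of $C$ in $V^*/\RR\xi$ then has nonempty interior, so its squares span $\Sym^2(V^*/\RR\xi)$. But these squares lie in a subspace of dimension less than $s$, a contradiction.

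A list of $s+j$ covectors which is not sufficient contains a sublist of the same rank with at most $s-1$ members. Each of the other members lies in the set $C$ of this sublist, and there are at least $j+1$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:all}]
By Whitney's theorem \cite{Whitney}, $M$ immerses in $\RR^{2n-1}$. Let $\mathcal V$ be the normal bundle, of rank $n-1$. Regard the immersion as a map to $\RR^{2n-1}\times\RR^{s+1}=\RR^{s_n+n}$, and let $\bn_1,\ldots,\bn_{s+1}$ be the standard basis of the second factor.

Set $m=s+n-1$. Choose $1$-forms $\xi_1,\ldots,\xi_m$ and sections $u_1,\ldots,u_{n-1}$ of $\mathcal V$. Let $Z_j\subseteq M$ be the closed set where $\xi_1,\ldots,\xi_{s+j}$ are not sufficient, so that $Z_0\supseteq Z_1\supseteq\cdots$. Let $D_j$ be the closed set where $u_1,\ldots,u_j$ are linearly dependent, a condition of codimension $n-j$.

By Lemma \ref{lemma:codim}, the conditions defining $Z_{n-1}$ and $Z_{j-1}\cap D_j$ have codimension at least $2n$ and $2j+n-j$, respectively. Both numbers exceed $n$ for $1\le j\le n-1$. By transversality, all these sets are empty for a generic choice of forms and sections.

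Let $\hat u_j$ be the $j$-th unit vector given by the Gram--Schmidt process, defined outside $D_j$. Choose $\psi_j:M\to[0,1]$ with support disjoint from $D_j$ and equal to $1$ on an open set $O_j\supseteq Z_{j-1}$. Set $\bn_{s+1+j}=\psi_j\hat u_j$. Multiply $\xi_{s+j}$ by a function supported in $O_1\cap\cdots\cap O_j$ and equal to $1$ on $Z_{j-1}$. The normal fields then satisfy the second condition in the definition of a twisting system.

Given $x\in M$, let $j$ be the least index with $x\notin Z_j$. The forms $\xi_1,\ldots,\xi_{s+j}$ were not changed at $x$, so the new list is sufficient there. Theorem \ref{theo:twist} applies, and $s_n+n>2n$.
\end{proof}

\section{Final Remarks}
\label{sect:final}

The construction also produces free maps. Suppose that the squares $\xi_i^2$ span all quadratic forms on each tangent space. Then $A^\perp$ is injective for every jet in $\cK_0$. Since $J_\Lambda F_\infty$ is within $O(L^{-1/8})$ of $\cK_0$, the map $F_\infty$ is free for large $L$. Taking $m=s_n$, we see that every closed parallelizable Riemannian $n$-manifold has a free isometric embedding in $\RR^{s_n+n+1}$.

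Theorem \ref{theo:parallel} is sharp for $n=2$, since a flat torus has no smooth isometric immersion in $\RR^3$. For $n\ge3$, our method does not decide the case $q=s_n$. The extra dimension is used twice: it gives $P_\xi$ a kernel, and it gives the last rotation in \eqref{eq:Psi} a plane in which to turn.

We do not know whether $\RR^{s_n+1}$ suffices for isometric immersions of all closed manifolds. The additional $n-1$ dimensions in Theorem \ref{theo:all} serve only to construct a twisting system. We have not treated global embeddings of noncompact manifolds or the real analytic category.

\begin{thebibliography}{99}

\bibitem{BGY} R. Bryant, P. Griffiths and D. Yang, Characteristics and existence of isometric embeddings, \emph{Duke Math. J.} 50 (1983).

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent, preprint, 2025.

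\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in \emph{Nonlinear Partial Differential Equations}, Abel Symposia 7, Springer, 2012.

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-Principle}, Amer. Math. Soc., 2002.

\bibitem{GS} V. Goulart and N. C. Saldanha, Locally convex curves and the Bruhat stratification of the spin group, arXiv:1904.04799.

\bibitem{Greene} R. E. Greene, Isometric embeddings of Riemannian and pseudo-Riemannian manifolds, \emph{Mem. Amer. Math. Soc.} 97 (1970).

\bibitem{PDR} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{Gromov17} M. Gromov, Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems, \emph{Bull. Amer. Math. Soc.} 54 (2017).

\bibitem{GR} M. Gromov and V. Rokhlin, Embeddings and immersions in Riemannian geometry, \emph{Russian Math. Surveys} 25 (1970).

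\bibitem{Gunther} M. G\"unther, Isometric embeddings of Riemannian manifolds, in \emph{Proceedings of the International Congress of Mathematicians (Kyoto, 1990)}.

\bibitem{HH} Q. Han and J.-X. Hong, \emph{Isometric Embedding of Riemannian Manifolds in Euclidean Spaces}, Amer. Math. Soc., 2006.

\bibitem{Hirsch} M. W. Hirsch, Immersions of manifolds, \emph{Trans. Amer. Math. Soc.} 93 (1959).

\bibitem{Hormander} L. H\"ormander, The boundary problems of physical geodesy, \emph{Arch. Rational Mech. Anal.} 62 (1976).

\bibitem{Kallen} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978).

\bibitem{Kuiper} N. H. Kuiper, On $C^1$-isometric imbeddings I, II, \emph{Indag. Math.} 17 (1955).

\bibitem{Nash1} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954).

\bibitem{Nash2} J. Nash, The imbedding problem for Riemannian manifolds, \emph{Ann. of Math.} 63 (1956).

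\bibitem{Petrunin} A. Petrunin, Nash's theorem via G\"unther's trick, arXiv:2606.13564.

\bibitem{Poznyak} \`E. G. Poznyak, Isometric immersions of two-dimensional Riemannian metrics in Euclidean space, \emph{Russian Math. Surveys} 28 (1973).

\bibitem{Whitney} H. Whitney, The singularities of a smooth $n$-manifold in $(2n-1)$-space, \emph{Ann. of Math.} 45 (1944).

\end{thebibliography}

\end{document}
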